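\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qst}[thm]{Question}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}

\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fj}{\mathfrak j}
\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\lt}{\otimes^{\mathbf L}}
\newcommand{\uu}{\langle\mathbf u\rangle}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hilb}{Hilb}

\title[Ideals with Few Generators]{Ideals with Few Generators and Transcendental Poincar\'e Series}
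\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask how many equations are needed to make the resolution of the residue field complicated. Over any field we give five quadrics that define a ring with transcendental Poincar\'e series. Seven equations realize every Poincar\'e series, up to a rational transformation and a substitution $t\mapsto t^j$. Three equations never suffice: in every characteristic they define a Golod image of a complete intersection, and we compute its Poincar\'e series.
\end{abstract}

\maketitle

\section{Introduction}

In what follows $(S,\m,k)$ is a regular local ring of dimension $n$, and $R=S/I$ with $I\subseteq\m^2$. Graded rings are treated by localizing. The Poincar\'e series of a finitely generated module $M$ is $P^R_M(t)=\sum_i\dim_k\Tor^R_i(M,k)t^i$. Serre and Kaplansky asked whether $P^R_k$ is always rational, and Anick \cite{Anick} showed that it is not. Our subject is the following refinement.

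\begin{qst}\label{Q1}
For which $g$ is $P^R_k$ rational whenever $I$ has at most $g$ generators? Does some fixed $g$ already account for all Poincar\'e series?
\end{qst}

For the finite resolution of $R$ over $S$, three generators account for everything. Burch \cite{Burch} showed that their projective dimension is unbounded, and Bruns \cite{Bruns} that they realize the tail of every finite free resolution. Beder, McCullough, N\'u\~nez-Betancourt, Seceleanu, Snapp and Stone \cite{BMN} found three forms of degree $d$ with projective dimension at least $\sqrt d^{\sqrt d-1}$. This is a lower bound for Stillman's question, which Ananyan and Hochster later answered \cite{AH}.

Much less is known about Question~\ref{Q1}. For $g\le2$ the ring is a complete intersection or is Golod \cite{Shamash}. Rationality also holds when $\pd_SR\le3$ \cite{Scheja,AKM}, and for almost complete intersections of projective dimension four in which $2$ is a unit \cite{KP}. These results do not reach the ideals of \cite{Bruns} or \cite{BMN}. Anick's ideal has seven quadrics and also contains $\m^3$.

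We prove three results.
\begin{itemize}
\item Five quadrics can define a ring with transcendental Poincar\'e series (Theorem~\ref{five}).
\item An analog of Bruns's theorem holds for Poincar\'e series, with seven generators in place of three (Theorem~\ref{seven}).
\item With three generators, $R$ is a Golod image of a complete intersection. If moreover $\pd_SR\ge4$, then $P^R_k$ is an explicit function of $n$, the Betti numbers over $S$, and one integer $0\le r\le3$ (Theorem~\ref{three}).
\end{itemize}
So a smallest counterexample to the Serre--Kaplansky question has four or five equations. We have not decided which.

Section~\ref{S2} collects background. Section~\ref{S3} contains the two constructions, and Section~\ref{S4} treats three-generated ideals. In Section~\ref{S5} we compute the series for ideals from \cite{BMN} and pose some questions.

\section{Preliminaries}\label{S2}

Our reference for dg algebras is \cite{Av}. They are nonnegatively graded and strictly graded-commutative, and $\langle\ \rangle$ denotes adjunction of exterior and divided power variables. Let $K^S$ be the Koszul complex on minimal generators of $\m$, and put $K^R=R\otimes_SK^S$. Then $H(K^R)=\Tor^S(R,k)$ as algebras.

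Write $\bar a=(-1)^{|a|+1}a$. A \emph{defining system} in a dg algebra $X$ is a family of elements $\mu_{ij}$ of positive degree, for $1\le i\le j\le m$ and $(i,j)\ne(1,m)$, with
\[ d\mu_{ij}=\sum_{l=i}^{j-1}\bar\mu_{il}\,\mu_{l+1,j}. \]
Its \emph{Massey cycle} is $\sum_{l=1}^{m-1}\bar\mu_{1l}\,\mu_{l+1,m}$. Suppose $H_0(X)=k$, and fix a homogeneous basis of $H_{\ge1}(X)$. A \emph{trivial Massey operation} assigns an element of $X$ to each word in this basis. A letter is assigned a cycle that represents it. A longer word is assigned an element whose boundary is the Massey cycle formed from its proper subwords.

We use Golod's resolution in the following form \cite{Gu}, \cite[\S5.2]{Av}. Let $X$ be a dg $R$-algebra of finite free modules, with $X_0=R$, $H_0(X)=k$ and $dX\subseteq\m X$. If $X$ has a trivial Massey operation with values in $\m X$, then
\begin{equation}\label{golod}
P^R_k(t)=\frac{\sum_i\rank(X_i)t^i}{1-t\sum_{i\ge1}\dim_kH_i(X)t^i}.
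\end{equation}
A surjection of local rings $Q\to R$ is \emph{Golod} if $P^R_k=P^Q_k/(1+t-tP^Q_R)$. The next criterion extends an argument of Shamash \cite{Shamash}.

\begin{lemma}\label{rankone}
Let $(Q,\n)$ be a local ring and $\fa$ an ideal. Suppose the inclusion $\fa\to Q$ equals $\sum_ix_i\varphi_i$, where $x_i\in\n$ and the linear maps $\varphi_i:\fa\to\n$ satisfy $\varphi_i(v)\varphi_j(v')=\varphi_j(v)\varphi_i(v')$ for all $v,v'\in\fa$. Then $Q\to Q/\fa$ is Golod.
\end{lemma}

\begin{proof}
Let $Y$ be the acyclic closure of $k$ over $Q$, and choose $\theta_i\in Y_1$ with $d\theta_i=x_i$. For a cycle $y\in\fa Y=\fa\otimes Y$, the element $\sum\theta_i\varphi_i(y)\in\n Y$ has boundary $y$. These elements therefore represent all of $H_{\ge1}(Y/\fa Y)$. The product of any two is zero, because the $\theta_i$ alternate. Now apply \eqref{golod}.
\end{proof}

Section~\ref{S4} uses two deep results, for $S$ complete. First, each domain $S/\p$ has a complete big Cohen--Macaulay module $M$ \cite{Ho,Andre}. That is, $M\ne\m M$ and $H^i_\m(M)=0$ for $i<\dim S/\p$.

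Second, let $X$ be the blowup of a nonzero ideal of $S$. Let $Y\to X$ be a resolution of singularities if $k$ has characteristic zero, and the absolute integral closure otherwise. Then every globally generated line bundle $\LL$ on $X$ satisfies
\begin{equation}\label{van}
H^i_\m\bigl(\mathbf R\Gamma(Y,\LL^{-1})\bigr)=0\qquad\text{for }i<n.
\end{equation}
Indeed $\LL$ is big over $S$, as $X\to\operatorname{Spec}S$ is birational. So \eqref{van} is dual to \cite[Theorem B]{Mu} in the first case, and is Bhatt's vanishing theorem \cite{Bhatt}, \cite[Theorem C]{BMP} in the second. We apply both results through a standard lemma.

\begin{lemma}\label{flat}
Let $C$ be a bounded, derived $\m$-complete complex with $H^i_\m(C)=0$ for $i<n-c$, and let $L$ be a finitely generated $S$-module. Then $H_i(L\lt_SC)=0$ for $i>c$, and every $L$-regular element acts injectively on $H_c(L\lt_SC)$.
\end{lemma}

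\begin{proof}
For $L=k$ the vanishing follows from the self-duality of $K^S$. Induct on $\dim L$. We may assume $L=S/\p$ with $\p\ne\m$. Take $h\in\m\setminus\p$. For $i>c$, the module $H_i(L\lt C)/hH_i(L\lt C)$ embeds in $H_i(L/hL\lt C)=0$. Since $H_i(L\lt C)$ is derived complete, it vanishes by Nakayama's lemma. The last assertion follows from $H_{c+1}(L/hL\lt C)=0$.
\end{proof}

\section{Ideals with Five and Seven Generators}\label{S3}

Let $k$ be any field. Both constructions start from the Koszul algebra
\[ R_0=k[a,b,c,d]/(a^2,\,ab,\,cd,\,d^2). \]
Its Yoneda algebra is the graded tensor product $U_0=k\langle\alpha,\beta\rangle/(\beta^2)\otimes k\langle\delta,\gamma\rangle/(\gamma^2)$, where the brackets here denote free associative algebras. Thus $\Hilb_{U_0}=(1+t)^2/(1-t-t^2)^2$.

\begin{thm}\label{five}
The ring
\[ R=k[a,b,c,d,y]/(a^2,\ ab,\ cd,\ d^2,\ ay+dy+bc) \]
has transcendental Poincar\'e series. If $\operatorname{char}k\ne2$, then
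\[ \frac{t}{P^R_k(t)}=\frac{(1-t-t^2)^2}{1+t}\prod_{i\ge1}\frac{1-t^{2i}}{1+t^{2i-1}}-\frac{1-3t}{(1+t)^2}-t^2. \]
\end{thm}

This ideal is obtained from Anick's by discarding $b^2$, $c^2$ and $\m^3$. The bracket computation below follows Anick \cite{Anick} and L\"ofwall--Roos \cite{LR}. In place of the condition $\m^3=0$ we use regularity two, which also gives L\"ofwall's formula \cite{Lo}.

\begin{lemma}\label{regtwo}
Let $R$ be a quadratic algebra with $\reg R\le2$ over its polynomial ring, and let $U$ be its quadratic dual. Then $t/P^R_k(t)=(1+t)/\Hilb_U(t)-\Hilb_R(-t)$.
\end{lemma}

\begin{proof}
Let $Y$ be the graded acyclic closure of $k$ over $R$. It is a minimal resolution. The \emph{row} of an element is its internal degree minus its homological degree, so the differential raises rows by one. The variables in row $0$ generate a dg subalgebra $X$, the linear strand of $Y$. By \cite{Lo}, $\sum\rank(X_i)t^i=\Hilb_U(t)$.

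As $X$ is semifree over $K^R$ with a basis in row $0$, its homology lies in rows $\le2$. On the other hand, $H_i(X)\cong H_{i+1}(Y/X)$ for $i\ge1$, and $Y/X$ lies in rows $\ge1$. So $H_{\ge1}(X)$ lies in row $2$. We can therefore build a trivial Massey operation that puts a word of length $m$ in row $m+1$: for $m\ge2$ the Massey cycle lies in row $m+2\ge4$, and so is a boundary. These values lie in $\m X$.

Put $h(t)=\sum_{i\ge1}\dim H_i(X)t^i$. Euler characteristics give $1+t^2h(t)=\Hilb_R(-t)\Hilb_U(t)$. Substitute this in \eqref{golod}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{five}]
We have
\[ R_0[y]=k[b,c,y]\oplus a\,k[c,y]\oplus d\,k[b,y]\oplus ad\,k[y]. \]
In this ring $f=ay+dy+bc$ generates the ideal $f\,k[b,c,y]\oplus ady\,k[y]$. So the filtration $R\supset(a,d)\supset(ad)\supset0$ has quotients
\[ k[b,c,y]/(bc),\qquad k[c,y](-1)\oplus k[b,y](-1),\qquad k(-2). \]
Hence $\reg R\le2$ and $\Hilb_R(t)=(1+3t)/(1-t)^2+t^2$.

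The dual $U$ has generators $\alpha,\beta,\gamma,\delta,\eta$ of degree one. In terms of graded commutators, its relations are
\begin{gather*}
\beta^2=\gamma^2=\eta^2=0,\qquad[\alpha,\gamma]=[\alpha,\delta]=[\beta,\delta]=[\beta,\eta]=[\gamma,\eta]=0,\\
[\alpha,\eta]=[\delta,\eta]=[\beta,\gamma].
\end{gather*}
It is a Hopf algebra with primitive generators. Set $\eta_1=\eta$ and $\eta_{i+1}=[\alpha,\eta_i]$. Since $[\alpha,\delta]=0$, we have $[\delta,\eta_i]=(-1)^{i-1}\eta_{i+1}$. So $\eta_i$ lies in the subalgebra generated by $\alpha,\eta$, and also in the one generated by $\delta,\eta$. It therefore commutes with $\gamma$ and with $\beta$, and hence with $\eta_2=[\beta,\gamma]$. Applying $[\alpha,-]$ repeatedly gives $[\eta_i,\eta_j]=0$ for all $i,j$.

No $\eta_i$ is zero. Indeed, the $3\times3$ matrix units
\[ \alpha\mapsto E_{11},\quad\beta\mapsto E_{12},\quad\gamma\mapsto E_{23},\quad\delta\mapsto E_{33},\quad\eta\mapsto E_{13} \]
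satisfy the relations, and every $\eta_i$ maps to $E_{13}$.

Thus the $\eta_i$ generate a graded-commutative normal Hopf subalgebra $W$, with quotient $U/(\eta)=U_0$. By \cite[Theorem 4.4]{MM}, $\Hilb_U=\Hilb_W\Hilb_{U_0}$. Products of distinct $\eta_i$ are linearly independent, as one sees by applying iterated coproducts. So, coefficientwise,
\[ \prod_{i\ge1}(1+t^i)\ \le\ \Hilb_W(t)\ \le\ \prod_{i\ge1}(1-t^i)^{-1}. \]
The series $\Hilb_W$ has integer coefficients of superpolynomial growth and radius of convergence $1$. It is therefore not rational, and by Fatou's theorem it is transcendental.

If $\operatorname{char}k\ne2$, then $U$ is the enveloping algebra of the Lie superalgebra with the same presentation, in which the $\eta_i$ are a basis of an ideal. The Poincar\'e--Birkhoff--Witt theorem gives $\Hilb_W=\prod(1+t^{2i-1})/(1-t^{2i})$. Lemma~\ref{regtwo} now gives both assertions.
\end{proof}

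Two power series are \emph{rationally related} if one is obtained from the other by an invertible fractional linear transformation over $\mathbb Q(t)$.

\begin{thm}\label{seven}
Let $\mathcal A$ be a finitely presented graded associative $k$-algebra generated in degree one. There are an integer $j\ge1$ and an ideal $I$ with at most seven generators, in a localized polynomial ring $S$ over $k$, such that $P^{S/I}_k(t)$ is rationally related to $\Hilb_{\mathcal A}(t^j)$.
\end{thm}

\begin{proof}
We encode $\mathcal A$ as a bimodule, in the manner of \cite{LR,Jac}, and then adapt Bruns's argument \cite{Bruns} to a singular base.

{\bf Step 1: a complex over $R_0$.} Suppose $\mathcal A$ has $m$ generators, and fix an even $j\ge m+2$. For $1\le i\le m$ put $w_i=\alpha^i\beta\alpha^{j-1-i}$ and $w'_i=\delta^i\gamma\delta^{j-1-i}$. A word in $\alpha,\beta$ avoiding $\beta^2$ factors uniquely as a word not ending in any $w_i$, followed by a product of $w_i$'s. So the $w_i$ and the $w_i'$ generate commuting free algebras $T$ and $T'$, and $U_0$ is a free right $T\otimes T'$-module.

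Let $w_i$ and $w'_i$ act on $\mathcal A$ by left and right multiplication by the $i$th generator. This module is cyclic and finitely presented: its relations are the $w_i-w_i'$ and the relations of $\mathcal A$. Hence
\[ N=U_0\otimes_{T\otimes T'}\mathcal A=U_0\big/\textstyle\sum_lU_0\zeta_l \]
for finitely many $\zeta_l\in\Ext^{n_l}_{R_0}(k,k)$, and $\Hilb_N=(1-mt^j)^2\Hilb_{U_0}(t)\Hilb_{\mathcal A}(t^j)$. Let $C$ be the fiber of $(\zeta_l):k\to\bigoplus_l\Sigma^{n_l}k$ in the derived category of $R_0$. The long exact sequence of $\Ext(-,k)$ gives
\[ P^{R_0}_C=(1+t^{-1})\Hilb_N+t^{-1}\bigl(\textstyle\sum_lt^{n_l}-1\bigr)\Hilb_{U_0}. \]

{\bf Step 2: a three-generated ideal.} Let $Q$ be $R_0[z_1,z_2,z_3]$ localized at the origin, a ring of depth three. Letting the $z_i$ act as zero on $C$ gives $P^Q_C=(1+t)^3P^{R_0}_C$. Let $W$ be the direct sum of $Q^2$ and a high syzygy in the minimal $Q$-resolution of $C$. Then $W$ is a second syzygy. The resolution is exact on the punctured spectrum, so there $W$ is locally free of a constant rank $s\ge2$, with trivial determinant.

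Adjoin variables to $Q$, and divide $W$ by $s-2$ generic linear combinations of its generators. Call the quotient $\overline W$. Adjoin more variables, and map $\overline W$ to a free module of rank three by three generic linear combinations of generators of $\overline W{}^*$. Let $Q'$ be the resulting polynomial ring over $Q$.

Where $W$ is free, the first map is a generic $s\times(s-2)$ matrix after a change of variables, and its maximal minors have grade at least three. So the open set $V$ on which $W$ is free and this map splits contains all primes of $Q'$ of depth at most two. On $V$ the module $\overline W$ is locally free of rank two with trivial determinant, and the second map is locally a generic $3\times2$ matrix. Its signed minors are functions on $V$, and they extend to $f_1,f_2,f_3\in Q'$. We obtain a complex
\[ 0\to Q'^{\,s-2}\to W\otimes_QQ'\to Q'^{\,3}\xrightarrow{(f_1,f_2,f_3)}Q'. \]
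It is exact on $V$ by the Hilbert--Burch theorem, and so everywhere by the acyclicity lemma of Peskine and Szpiro. The $f_i$ are quadratic forms in the last set of variables, so they vanish at the origin. Localize there. The Poincar\'e series of $Q'/(f_1,f_2,f_3)$ over $Q'$ then differs from $t^2P^Q_W$ by a polynomial.

{\bf Step 3: the ring.} Adjoin one more variable $x$, localize again to get $Q''$, and put $R=Q''/(xf_1,xf_2,xf_3)$. This ring is defined by $4+3$ equations. Lemma~\ref{rankone}, with $\varphi$ equal to division by $x$, shows that $Q''\to R$ is Golod. As $P^{Q''}_k$ is rational, $P^R_k$ is rationally related in turn to $P^{Q''}_R$, $P^Q_W$, $P^{R_0}_C$ and $\Hilb_{\mathcal A}(t^j)$.
\end{proof}

\begin{cor}
For every noetherian local ring $Q$ with residue field $k$, there are $j\ge1$ and a ring $R$ defined by at most seven equations such that $P^R_k(t)$ is rationally related to $P^Q_k(t^j)$.
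\end{cor}

\begin{proof}
Anick and Gulliksen \cite{AG} show that $P^Q_k$ is rationally related to the Hilbert series of an algebra $\mathcal A$ as in the theorem.
\end{proof}

\section{Ideals with Three Generators}\label{S4}

Write $K=K^R$ and $H=H(K)$.

\begin{thm}\label{three}
Let $I$ be minimally generated by three elements that do not form a regular sequence, and let $r=\dim_k(H_1\cdot H_1)$.
\begin{enumerate}
\item There is a regular sequence $\mathbf f$ in $I$, of length at most two, such that $S/(\mathbf f)\to R$ is Golod.
\item If $\pd_SR\ge4$, then $H_{\ge1}\cdot H_{\ge2}=0$ and
\begin{equation}\label{formula}
\frac{(1+t)^n}{P^R_k(t)}=1+t-tP^S_R(t)+r(t^3+t^4)-\binom r3(t^5+t^6).
\end{equation}
\end{enumerate}
\end{thm}

The proof needs several lemmas. In them $S$ is complete and $k$ is algebraically closed. Through Lemma~\ref{link}, $I$ may be any nonzero proper ideal.

For a subspace $V\subseteq H_q$, let $K(V)$ be the dg ideal consisting of $K_{>q}$ and the cycles of degree $q$ with class in $V$. Call $V$ \emph{null} if the multiplication $K(V)\lt_KK(V)\to K$ is zero in the derived category $D(K)$. This property passes across quasi-isomorphisms of dg algebras. The following lemma, in the spirit of \cite{GM}, explains its use.

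\begin{lemma}\label{massey}
Let $V$ be null and let $X$ be a dg algebra semifree over $K$. If a defining system in $X$ has all $\mu_{1j}$ and all $\mu_{jm}$ in $\n=K(V)X$, then its Massey cycle is a boundary.
\end{lemma}

\begin{proof}
By base change, $\n\lt_X\n\to X$ is zero. Let $P$ be the semifree right $X$-module with basis $p_1,\dots,p_{m-1}$, where $|p_j|=|\mu_{1j}|$ and $dp_j=\sum_{l<j}\bar p_l\,\mu_{l+1,j}$. Then $p_j\mapsto\mu_{1j}$ is a chain map $P\to\n$. The element $\sum_l\bar p_l\otimes\mu_{l+1,m}$ is a cycle of $P\otimes_X\n$ that maps to the Massey cycle. So the Massey class comes from $H(\n\lt_X\n)$.
\end{proof}

\begin{lemma}\label{test}
Let $A\to K$ be a quasi-isomorphism of dg algebras. Let $A\to A'\to A''$ be maps of dg algebras whose composite has a left inverse in $D(A)$. Let $\fj\subseteq A'$ be a dg ideal such that $\fj^2$ maps to zero in $A''$ and $H_i(A'/\fj)=0$ for $i>q$. Then $V=\ker(H_q(A)\to H_q(A'/\fj))$ is null.
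\end{lemma}

\begin{proof}
The homology of $A(V)$ lies in degrees $\ge q$, and that of $A'/\fj$ in degrees $\le q$. So the map $A(V)\to A'/\fj$ in $D(A)$ is determined by its effect on $H_q$, and is zero. Thus $A(V)\to A'$ lifts to $\fj$. It follows that $A(V)\lt_AA(V)\to A\to A''$ factors through $\fj^2$ and is zero. Now compose with the left inverse.
\end{proof}

We construct such left inverses in two ways. Let $G\to I$ be a minimal free cover with kernel $Z$, and let $F$ be a free dg algebra resolution of $R$ with $F_0=S$ and $F_1=G$. Its truncation $\overline F=(Z\to G\to S)$ is a dg algebra, in which $G\cdot G\subseteq Z$ is spanned by the Koszul relations.

\begin{lemma}\label{bcm}
Let $\p\supseteq I$ be a prime of height two, and let $\G$ be a free dg algebra resolution of $k$ over $S/\p$ that extends $K^{S/\p}$. Then $F\otimes K^S\to\overline F\otimes_S\G$ has a left inverse in $D(F\otimes K^S)$. If $I$ is unmixed of height two and $I_\p$ is not a complete intersection, the same holds after dividing the target by the ideal generated by $G\cdot G$.
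\end{lemma}

\begin{proof}
Take a complete big Cohen--Macaulay $S/\p$-module $M$, an element $v\in M$, and a linear map $M\to k$ sending $v$ to $1$. By Lemma~\ref{flat}, $F\otimes M\to\overline F\otimes M$ is a quasi-isomorphism. So we have maps
\[ \overline F\otimes\G\xrightarrow{\ v\ }\overline F\otimes M\otimes_{S/\p}\G\xleftarrow{\ \simeq\ }F\otimes M\otimes_{S/\p}\G\longrightarrow F\otimes k. \]
The resulting composite $F\otimes K^S\to F\otimes k$ is a quasi-isomorphism. This proves the first assertion.

For the second, we show that $\kappa\otimes v=0$ for each Koszul relation $\kappa$. This element lies in $\Tor_2^S(R,M)\subseteq Z\otimes M$ and is killed by $\p$. The ring $R_\p$ is Golod \cite{Scheja}, so $\kappa\in\p Z_\p$, and an element outside $\p$ also kills $\kappa\otimes v$. Its annihilator therefore contains an $R$-regular element. Lemma~\ref{flat} finishes the proof.
\end{proof}

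The second construction is the heart of the argument. It places Koszul cycles in an ideal of square zero, as Herzog and Huneke \cite{HH} do by differentiation. The equation $\iota_1^2=0$ below is the Koszul complex proof of the Brian\c con--Skoda theorem, in the derived form of \cite{MMRS}. Lazarsfeld and Lee \cite{LL} earlier applied such complexes to syzygies.

\begin{lemma}\label{blowup}
Let $0\ne\fa\subseteq I$ be an ideal such that $\fa_\p$ has a two-generated reduction for every $\p\in\Ass R$. Let $\fb\subseteq\m$ have analytic spread at least three, and let $v,v'\in\fb$. There is a dg $K^S$-algebra $\G$, with dg ideals $\G_\fa\supseteq\fa\G$ and $\G_\fb\supseteq\fb\G$, such that:
\begin{enumerate}
\item $\G/\G_\fa$ and $\G/\G_\fb$ have no homology above degree one.
\item An element of $K^S_1$ with boundary $v$ or $v'$ is a boundary in $\G/\G_\fb$.
\item If $h\in S$ and $h\fb\subseteq\fa$, then $h\G_\fb\subseteq\G_\fa$. The same holds with $\fa$ and $\fb$ exchanged.
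\item $K\to\G/(I\G+\G_\fa^2)$ has a left inverse in $D(K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $Y$ as in \eqref{van} for the blowup of $\fa\fb$. For $w\in\Z^2$ put $\LL^w=(\fa\OO_Y)^{w_1}(\fb\OO_Y)^{w_2}$, and form the $\Z^2$-graded domain $T=\bigoplus_wH^0(Y,\LL^w)$. We call this grading the \emph{weight}. The rational function $1$ gives elements $\iota_1\in T_{(-1,0)}$ and $\iota_2\in T_{(0,-1)}$, with $\fa\subseteq\iota_1T_{(1,0)}$ and $\fb\subseteq\iota_2T_{(0,1)}$.

The closed fiber of the blowup of $\fb$ is projective of dimension at least two. So the sections $v/\iota_2$ and $v'/\iota_2$ vanish at a common closed point of $Y$ over $\m$. Evaluation there gives $T\to k[\Z^2]$, which is surjective in all weights $w\in\N^2$. By Tate's process, adjoin to $T\otimes_SK^S$ variables with weights in $\N^2$, to obtain a dg algebra $E$ such that $E_w\to k$ is a quasi-isomorphism for every $w\in\N^2$. Set
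\[ \G=E_{(0,0)},\qquad\G_\fa=\iota_1E_{(1,0)},\qquad\G_\fb=\iota_2E_{(0,1)}. \]

The $\iota_i$ are nonzerodivisors on $E$, which gives (1). Also $H_1(\G/\G_\fb)$ embeds in $H_0(E_{(0,1)})=k$, and an element with boundary $v$ maps to the value of $v/\iota_2$. This gives (2). For (3), note that $h\iota_2\in\iota_1T_{(1,-1)}$.

For (4), fix a finite affine cover of $Y$. Let $C_w$ be the \v Cech complex of $\LL^w$, and let $\widehat C_w$ be its derived completion, computed as Hom from the telescope complex. Then $\widehat C=\bigoplus\widehat C_w$ is a bounded complex of graded $T$-modules. Since $k$ is derived complete, evaluation factors as $T\to\widehat C\to k[\Z^2]$. Put $M=F\otimes_S\widehat C$ and $N=H_0(M)$. By \eqref{van} and Lemma~\ref{flat}, for $w\in\N^2$ we have $H_{>0}(M_{-w})=0$, and $R$-regular elements act injectively on $N_{-w}$.

We claim that $\iota_1^2=0$ in $N$. Let $\p\in\Ass R$, and let $h_1,h_2\in\fa$ generate a reduction of $\fa_\p$. Over $S_\p$ they generate $\LL=\fa\OO_Y$, so the Koszul complex
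\[ 0\to\LL^{-2}\to\LL^{-1}\oplus\LL^{-1}\to\OO_Y\to0 \]
is exact there. It is a subcomplex of $K(h_1,h_2;S)\otimes\LL^{-2}$ that contains the section $\iota_1^2$. As $K(h_1,h_2;S)$ maps to $F$, the class of $\iota_1^2$ in $H_0(F\otimes C_{(-2,0)})$ vanishes at $\p$. This holds for all $\p\in\Ass R$, so an $R$-regular element kills the class. The claim follows.

Let $M'=\tau_{\ge0}M\subseteq M$. We have maps of dg $F\otimes K^S$-modules
\[ F\otimes K^S\longrightarrow(M'\otimes_TE)_{(0,0)}\longrightarrow F\otimes k \]
whose composite is a quasi-isomorphism. Since $E$ is free over $T$ on a basis with weights in $\N^2$, the middle term involves only the $M'_{-w}$ with $w\in\N^2$. It therefore maps quasi-isomorphically to $(N\otimes_TE)_{(0,0)}$. So the map from $F\otimes K^S$ to $(N\otimes_TE)_{(0,0)}$ has a left inverse. This map factors through $K$ and $\G/(I\G+\G_\fa^2)$, because $I$ and $\iota_1^2$ kill $1\in N$.
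\end{proof}

We will use the following remark twice. \emph{If $J$ is unmixed of height two and generically a complete intersection, but is not a complete intersection, then its analytic spread is at least three.} Otherwise $J$ has a two-generated reduction. That reduction is unmixed and agrees with $J$ at each minimal prime, so it equals $J$.

The next lemma will be applied to a link of our three-generated ideal. Its Cohen--Macaulay case is Scheja's theorem \cite{Scheja}. For squarefree monomial ideals, compare \cite{BCD}.

\begin{lemma}\label{link}
If $I$ is unmixed of height two and is not a complete intersection, then every Massey cycle in $K$ is a boundary.
\end{lemma}

\begin{proof}
In a defining system, $\mu_{ij}$ has degree at least three when $i<j$. So by Lemma~\ref{massey} it suffices to put any two classes of $H_1$ in a null subspace.

If $I_\p$ is not a complete intersection for some $\p\in\Ass R$, use Lemmas~\ref{bcm} and~\ref{test} with $A'=\overline F\otimes\G$ and $\fj=(G\oplus Z)\otimes\G$. Then $A'/\fj=\G$, so all of $H_1$ is null. Otherwise the analytic spread of $I$ is at least three. Apply Lemma~\ref{blowup} with $\fa=\fb=I$, and with $v,v'$ representing the two classes in $H_1=I/\m I$. Then use Lemma~\ref{test} with $A'=\G/I\G$ and $\fj=\G_\fa/I\G$, noting that $\G_\fa=\G_\fb$.
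\end{proof}

Now let $I$ have height two and three minimal generators. Any $f_1\in I\setminus\m I$ extends to generators $f_1,f_2,f_3$ with $f_1,f_2$ a regular sequence. Put
\[ B=S/(f_1,f_2),\qquad J=(f_1,f_2):f_3. \]
Then $J$ is unmixed of height two. Let $e_i\in K_1$ be the image of an element of $K_1^S$ with boundary $f_i$. Under $H_2=Z/\m Z$, the class of $e_ie_j$ corresponds up to sign to the Koszul relation $\kappa_{ij}$. Taking the last coordinate gives an exact sequence
\begin{equation}\label{ZJ}
0\to S\xrightarrow{\kappa_{12}}Z\to J\to0.
\end{equation}

\begin{lemma}\label{key}
Suppose that $\pd_SR\ge4$ or $r=3$. Then:
\begin{enumerate}
\item No such $J$ is a complete intersection.
\item Any two classes of $H_2$ lie in a null subspace.
\item Let $e\in K_1$ be a cycle with nonzero class. Every cycle $a_0\in K$ of degree at least two begins a sequence $a_0,a_1,\dots$ with $da_{i+1}=ea_i$.
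\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $J$ is a complete intersection, \eqref{ZJ} shows that $\pd_SR\le3$ and that $Z$ has at most three generators. If $r=3$, the Koszul relations then generate $Z$. This makes $f_1,f_2,f_3$ a regular sequence, a contradiction.

For the other parts we use the dg algebra $A=K^B\oplus K^{S/J}\varepsilon$, with $|\varepsilon|=1$ and $d\varepsilon=f_3$. The map $A\to K$ is a surjective quasi-isomorphism.

(2) Suppose first that $I_\p$ needs three generators at some prime $\p$ of height two. Then $Z\subseteq\p G$. In the notation of Lemma~\ref{bcm}, $Z\otimes\G$ is then a dg ideal of $\overline F\otimes\G$ with square zero, and the quotient has no homology above degree one. By Lemma~\ref{test}, all of $H_2$ is null.

Otherwise choose $f_1,f_2$ general, so that they generate $I_\p$ at every prime $\p\supseteq I$ of height two. No such prime contains $J$, so $J$ agrees with $(f_1,f_2)$ at its own minimal primes. By (1), $J$ has analytic spread at least three. The $\varepsilon$-components of our two classes lie in $H_1(K^{S/J})=J/\m J$. Represent them by $v,v'$, and apply Lemma~\ref{blowup} with $\fa=(f_1,f_2)$ and $\fb=J$. Put
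\[ A'=\G/\fa\G\oplus(\G/\fb\G)\varepsilon,\qquad A''=\G/(I\G+\G_\fa^2). \]
The image $\fj$ of $\G_\fa\oplus\G_\fb\varepsilon$ in $A'$ is a dg ideal, because $f_3\fb\subseteq\fa\subseteq\fb$. Its square maps to zero in $A''$. The quotient $A'/\fj=\G/\G_\fa\oplus(\G/\G_\fb)\varepsilon$ has no homology above degree two. Its $H_2$ embeds in $H_1(\G/\G_\fb)$, where both classes vanish. Lemma~\ref{test} applies.

(3) Choose the generators so that $e=e_1$, and work in $A$. Suppose $a_0,\dots,a_i$ have been found, with $\varepsilon$-components $b_0,\dots,b_i$. Then $eb_i$ is the Massey cycle of a defining system in $K^{S/J}$ for the word $e,\dots,e,b_0$, in which the longer words in $e$ alone are assigned zero. It is a boundary by (1) and Lemma~\ref{link}. So the cycle $ea_i$ is homologous to a cycle of $K^B$ of degree at least three. Since $H_{\ge3}(K^B)=0$, we can find $a_{i+1}$.
\end{proof}

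\begin{proof}[Proof of Theorem~\ref{three}]
Write $P=P^S_R$. If $I$ has height one, then $I=xI'$ with $x\in\m$ and $I'\subseteq\m$. So $S\to R$ is Golod by Lemma~\ref{rankone}, all products in $H_{\ge1}$ vanish, and both parts follow. Assume from now on that $I$ has height two.

Poincar\'e series and the ranks of products are unchanged by a flat local extension $S\to S'$ for which $\m S'$ is the maximal ideal. In computing them we may thus assume that $S$ is complete and $k$ is algebraically closed. The assertion $H_{\ge1}\cdot H_{\ge2}=0$ then follows from Lemma~\ref{key}(2),(3).

{\bf Case $\boldsymbol{r\le2}$}: Every element of $\bigwedge^2k^3$ is decomposable, so we can choose generators with $[e_2][e_3]=0$. Then $(0,f_3,-f_2)=\sum x_i\lambda^i$ with $x_i\in\m$ and $\lambda^i\in Z$. The cross product of two elements of $Z$ is an $S$-multiple of $(f_1,f_2,f_3)$, because the $f_j$ have no common factor. Over $D=S/(f_1)$, the formulas
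\[ \varphi_i(f_2)=-\lambda^i_3,\qquad\varphi_i(f_3)=\lambda^i_2 \]
therefore define maps on $I/(f_1)$ that satisfy Lemma~\ref{rankone}. So $D\to R$ is Golod.

Suppose $\pd_SR\ge4$. We have $r=\dim[e_1]H_1$. Keep $f_1$, and change $f_2,f_3$ so that $f_1,f_2$ is a regular sequence. Let $r'$ be $0$ if $\kappa_{12}\in\m Z$ and $1$ otherwise. Let $r''$ be $0$ if $f_1\in\m J$ and $1$ otherwise. In \eqref{ZJ} the relation $\kappa_{13}$ maps to $\pm f_1$. So $r=r'+r''$, and $J/(f_1)$ is the syzygy module of $f_2,f_3$ over $D$. Hence
\[ tP^S_{S/J}=P-1-2t-r't^2+(1-r')t^3,\qquad P^D_R=1+t+tP^D_{S/J}. \]

Next, $\Tor^D(S/J,k)$ is the homology of $K^{S/J}\langle u\rangle$, where $du=e_1$. Filter this complex by degree in $u$. By Lemma~\ref{link}, each cycle $b_0$ of positive degree in $K^{S/J}$ begins a sequence with $db_{i+1}=e_1b_i$. So $b_0u^{(j)}$ extends to a cycle $\sum_i\pm b_iu^{(j-i)}$. The only differential in the spectral sequence is thus $u^{(j)}\mapsto[e_1]u^{(j-1)}$, which gives
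\[ (1-t^2)P^D_{S/J}=P^S_{S/J}-r''(t+t^2). \]
Substituting these identities in $(1+t)^n/P^R_k=(1-t^2)(1+t-tP^D_R)$ gives \eqref{formula}.

{\bf Case $\boldsymbol{r=3}$}: Fix generators with $f_1,f_2$ a regular sequence. For $q=2,3$, let $\mathbf u=u_1,\dots,u_q$ and $X_q=K\uu$, where $du_i=e_i$. Let $\Gamma_q=k\uu$. Put $N=K(H_2)$ and $N'=K(H_3)$.

Filtering by degree in $\mathbf u$ gives a spectral sequence $H_{\ge2}\otimes\Gamma_q\Rightarrow H(N\uu)$. We claim that it degenerates. A first nonzero differential $d^s$ commutes with the operators $\partial/\partial u_i$, so it is nonzero on $\mathbf u$-degree $s$. There it is given by maps $\sigma_\nu:H_{\ge2}\to H_{\ge2}$, indexed by $|\nu|=s$. Let $\xi\in S^q$ have nonzero image in $k^q$, and substitute $u=\sum\xi_iu_i$. By Lemma~\ref{key}(3) the one-variable spectral sequence degenerates, so $\sum_\nu\xi^\nu\sigma_\nu=0$. As $k$ is infinite, all $\sigma_\nu$ vanish. This proves the claim. In particular we have an exact sequence
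\begin{equation}\label{NN}
0\to H(N'\uu)\to H(N\uu)\to H_2\otimes\Gamma_q\to0.
\end{equation}

The homology of $(K/N)\uu$ is $k\oplus\Omega_q$, where $\Omega_q$ is the cokernel of the differential $\Gamma_q\to H_1\otimes\Gamma_q$. Consider the connecting map $\Omega_q\to H(N\uu)$, followed by the map to $H_2\otimes\Gamma_q$. The composite is induced by the differential of $(\bigwedge H_1)\uu$ and the map $\bigwedge^2H_1\to H_2$, which is injective since $r=3$. So the composite is injective for $q=3$. For $q=2$ its kernel is spanned by the cycle $e_3$. Counting dimensions, the series $h_q=\sum_{i\ge1}\dim H_i(X_q)t^i$ is
\[ h_q=\frac{P-4-3t+t^{-2}}{(1-t^2)^q}-t^{-2}+(3-q)(1+t). \]
For both values of $q$ this gives
\begin{equation}\label{both}
(1-t^2)^q(1-th_q)=1+t-tP+3t^3+3t^4-t^5-t^6.
\end{equation}

Now take $q=3$. The injectivity above and \eqref{NN} show that $H(N\uu)\to H_{\ge1}(X_3)$ is surjective and that $H(N'\uu)\to H(X_3)$ is injective. So $H_{\ge1}(X_3)$ has a basis represented by cycles of the form
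\[ z\,\mathbf u^{(\nu)}+(\text{terms in }K_{\ge4}\uu), \]
where $z$ is a cycle of $K$ of degree at least two. We extend these to a trivial Massey operation, with values in $N'\uu$ on longer words. Given a word, Lemma~\ref{key}(2) provides a null $V\subseteq H_2$ such that $K(V)\uu$ contains the values on its first and last letters. This ideal also contains $N'\uu$. By Lemma~\ref{massey}, the Massey cycle is a boundary in $X_3$. It lies in $K_{\ge4}\uu\subseteq N'\uu$, so it is a boundary in $N'\uu$, as required.

Each value $\mu=\sum\mu_\nu\mathbf u^{(\nu)}$ lies in $\m X_3$. Indeed, by induction $d\mu\in\m^2X_3$. If some $\mu_\nu\notin\m K$, choose one with $|\nu|$ maximal. Since $e_i\in\m K$, we get $d\mu_\nu\in\m^2K$. This is impossible for an element of $K_{\ge1}$ outside $\m K$.

Now \eqref{golod} and \eqref{both} with $q=3$ give \eqref{formula}. Finally $H(X_2)=\Tor^B(R,k)$ and $P^B_k=(1+t)^n/(1-t^2)^2$. So \eqref{both} with $q=2$ says that $B\to R$ is Golod.
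\end{proof}

\begin{cor}\label{good}
If $I$ has at most three generators, then the series $P^R_M$, for all finitely generated $R$-modules $M$, are rational with a common denominator.
\end{cor}

\begin{proof}
By a theorem of Levin \cite[Proposition 5.18]{AKM}, this holds for every Golod image of a complete intersection. An ideal with at most two generators is a complete intersection or has height one.
\end{proof}

\begin{cor}
Over any field, the least number of equations defining a local ring with irrational Poincar\'e series is four or five.
\end{cor}

\begin{proof}
Combine Theorem~\ref{five} and Corollary~\ref{good}.
\end{proof}

\section{Examples and Questions}\label{S5}

Theorem~\ref{three} turns a finite Betti table into an infinite Poincar\'e series. We illustrate this with the two tables printed in \cite{BMN}. In each, the three syzygies of least degree are the Koszul relations, so $r=3$.

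\begin{eg}
The ideal $I_{2,(3,1)}$ has three quintic generators in eight variables, and total Betti numbers $1,3,53,184,287,248,124,34,4$. Hence
\[ P^R_k(t)=\frac{(1+t)^8}{1-3t^2-50t^3-181t^4-288t^5-249t^6-124t^7-34t^8-4t^9}. \]
\end{eg}

\begin{eg}
The ideal $I_{2,(2,1,2)}$ has three sextic generators in six variables, and total Betti numbers $1,3,75,247,320,188,42$. Hence
\[ P^R_k(t)=\frac{(1+t)^6}{1-3t^2-72t^3-244t^4-321t^5-189t^6-42t^7}. \]
\end{eg}

\begin{eg}
Corollary~\ref{good} fails for four generators. Apply Step 1 in the proof of Theorem~\ref{seven} to the algebra $U$ from the proof of Theorem~\ref{five}. A high syzygy of $C$ is then an $R_0$-module with transcendental Poincar\'e series, although $P^{R_0}_k$ is rational. Roos \cite{Roos} studies Koszul algebras with this kind of behavior.
\end{eg}

The case that remains concerns the residue field alone.

\begin{qst}
Is $P^R_k$ rational for every four-generated ideal $I$?
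\end{qst}

\begin{qst}
Can seven be lowered to six or five in Theorem~\ref{seven}?
\end{qst}

\end{document}
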